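\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ddc}{dd^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\mean}[2]{\left\langle #1\right\rangle_{#2}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
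\DeclareMathOperator{\real}{Re}
\DeclareMathOperator*{\osc}{osc}

\title{Harnack inequality and H\"older estimates for the linearized complex Monge-Amp\`ere equation on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Harnack inequality and H\"older estimates for the linearized complex Monge-Amp\`ere equation on a compact K\"ahler manifold, assuming only that the Monge-Amp\`ere density lies between two positive constants. This is a complex version of the theorem of Caffarelli and Guti\'errez with no smallness assumption. The sections of a convex function are replaced by balls of auxiliary K\"ahler metrics whose Ricci curvature is bounded below. The key step shows that, for such metrics, Lipschitz functions can be approximated by quasi-plurisubharmonic functions with constants depending only on the dimension.
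\end{abstract}

\noindent\textbf{Keywords.} linearized complex Monge-Amp\`ere equation, Harnack inequality, degenerate elliptic equations, Ricci curvature

\vspace{0.2cm}
\noindent\textbf{AMS Subject Classifications.} 35J70, 32W20, 35B65, 32Q15

\section{Introduction}

The theory of second order elliptic equations with rough coefficients has two stages. The first is a uniform bound, the Alexandrov-Bakelman-Pucci estimate. The second is the Harnack inequality, with the H\"older estimate that follows from it. For uniformly elliptic equations it is due to Moser \cite{Mos61} in divergence form and to Krylov and Safonov \cite{KS80} in nondivergence form.

Without uniform ellipticity the two stages behave differently. The uniform bound survives as long as the determinant of the coefficient matrix is bounded below, whereas the Harnack inequality is lost in general. Caffarelli and Guti\'errez \cite{CG97} discovered that it survives for the linearization of the real Monge-Amp\`ere operator, once balls are replaced by sections.

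\begin{theorem}\label{CG}
Let $\varphi$ be a smooth convex function on a convex domain $\Omega\subset\R^n$ with $\Lambda^{-1}\leq\det D^2\varphi\leq\Lambda$, and let $(\varphi^{jk})$ be the inverse of $D^2\varphi$. Assume that the section
$$S_t(x)=\{y\in\Omega \mid \varphi(y)<\varphi(x)+D\varphi(x)\cdot(y-x)+t\}$$
is relatively compact in $\Omega$. Then every nonnegative solution of $\sum\varphi^{jk}v_{jk}=0$ in $S_t(x)$ satisfies
$$\sup_{S_{t/K}(x)}v\leq C\inf_{S_{t/K}(x)}v,$$
where $K,C>1$ depend only on $n$ and $\Lambda$.
\end{theorem}

Caffarelli's strict convexity theorem \cite{Caf90} controls the size of the sections, so Theorem \ref{CG} gives H\"older estimates. These are a basic tool for fourth order equations, such as the affine maximal surface equation \cite{TW00} and Abreu's equation \cite{Don05}.

In the complex setting the first stage is well understood. Abja, Dinew and Olive \cite{ADO20} deduced from Ko\l odziej's theorem \cite{Kol98} a uniform estimate, with right-hand side in $L^p$ for $p>n$, for concave homogeneous operators dominating the Monge-Amp\`ere operator. Comparison with an auxiliary Monge-Amp\`ere equation also gives uniform estimates, bounds for Green's functions and Sobolev inequalities on compact K\"ahler manifolds \cite{GPT23,GPS24,GPSS23}.

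Much less is known about the second stage. Plurisubharmonic functions have no supporting planes and there is no complex version of John's lemma, so it is not even clear what a section should be. The closest result we know is due to Xu \cite{Xu24} and builds on work of Cheng and Xu \cite{CX23}. It gives an interior H\"older estimate when the density is close to $1$ and the potential is close to a given smooth strictly plurisubharmonic function. The estimates of Chen and Cheng \cite{CC21} for constant scalar curvature metrics avoid the question by using a second equation satisfied by the density. Here we carry out the second stage on compact K\"ahler manifolds, for arbitrary two-sided bounds on the density.

\subsection{Assumptions on the K\"ahler forms}

Let $X$ be a compact connected complex manifold of dimension $n\geq2$. We write $\ddc=i\partial\bar\partial$. For a K\"ahler form $\omega$ we put
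$$\tr_\omega\alpha=\frac{n\,\alpha\wedge\omega^{n-1}}{\omega^n},\qquad
\Delta_\omega v=\tr_\omega\ddc v,\qquad
|\partial v|^2_\omega=\tr_\omega(i\partial v\wedge\bar\partial v).$$
If $\omega=\beta+\ddc\varphi$, then $\Delta_\omega$ is the linearization at $\varphi$ of the operator $\varphi\mapsto\log(\beta+\ddc\varphi)^n$. All K\"ahler forms are smooth. The letters $C$ and $c$ denote positive constants whose values may vary.

Given a K\"ahler form $\beta$ and $\Lambda\geq1$, we consider the class
$$\Kc(\beta,\Lambda)=\{\omega=\beta+\ddc\varphi>0 \mid \Lambda^{-1}\beta^n\leq\omega^n\leq\Lambda\beta^n\}.$$
Potentials are normalized by $\sup_X\varphi=0$. Lebesgue and H\"older norms refer to $\beta$.

Most of the work is done under the following assumptions, in which the reference form is also allowed to degenerate.

\begin{definition}\label{def pair}
Let $A\geq1$. Two K\"ahler forms $(\theta,\omega)$ on $X$ form an \emph{$A$-pair} if:
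\begin{enumerate}[(a)]
\item {\bf Curvature:} $\Ric(\theta)\geq-\theta$.
\item {\bf Potential:} $\omega=\theta+\ddc\varphi$ with $|\varphi|\leq A$.
\item {\bf Volume:} $e^{-A}\theta^n\leq\omega^n\leq e^A\theta^n$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem Yau}
Multiplying $\beta$ and $\omega$ by the same constant, we may assume that $\Ric(\beta)\geq-\beta$. By Yau's uniform estimate \cite{Yau78}, there is then $A=A(X,\beta,\Lambda)$ such that $(\beta,\omega)$ is an $A$-pair for every $\omega\in\Kc(\beta,\Lambda)$.
\end{remark}

\subsection{Main results and comments}

\begin{theorem}\label{main thm}
Let $\omega\in\Kc(\beta,\Lambda)$ and $p>n$. Let $\Omega\subset X$ be open and connected, and let $E\subset\Omega$ be compact. Let $f\in L^p(\Omega)$ and let $v\in W^{2,p}_{\mathrm{loc}}(\Omega)$ satisfy
$$\Delta_\omega v=f\quad\text{in }\Omega.$$
Then
\begin{equation}\label{holder}
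\norm{v}_{C^\alpha(E)}\leq C\left(\norm{v}_{L^\infty(\Omega)}+\norm{f}_{L^p(\Omega)}\right).
\end{equation}
If $v\geq0$ in $\Omega$, then
\begin{equation}\label{harnack}
\sup_E v\leq C\left(\inf_E v+\norm{f}_{L^p(\Omega)}\right).
\end{equation}
Here $\alpha=\alpha(X,\beta,\Lambda,p)>0$ and $C=C(X,\beta,\Lambda,p,\Omega,E)$.
\end{theorem}

The range $p>n$ is optimal already for $\omega=\beta$. The case $\Omega=X$ is allowed. Applying both estimates to $v-\min_Xv$ then gives
\begin{equation}\label{global}
\norm{v-\min\nolimits_Xv}_{C^\alpha(X)}\leq C\norm{\Delta_\omega v}_{L^p(X)}.
\end{equation}

Theorem \ref{main thm} rests on a scale invariant statement, which is the direct analogue of Theorem \ref{CG}. For an $A$-pair $(\theta,\omega)$ and $0<t\leq1$, let $\varphi_t$ be the smooth solution \cite{Aub78,Yau78} of
\begin{equation}\label{def phit}
(\theta+\ddc\varphi_t)^n=\exp\left(\frac{\varphi_t-\varphi}{t}+\varphi\right)\theta^n,
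\qquad
\theta_t:=\frac{\theta+\ddc\varphi_t}{t}>0.
\end{equation}
Note that $\varphi_1=0$ and $\theta_1=\theta$. We denote by $d_t$ and $B_t(x,R)$ the distance and the open balls of $\theta_t$.

\begin{theorem}\label{thm sections}
There are $R_*,K,C>1$ and $\sigma\in(0,1)$, depending only on $n$ and $A$, such that for every $A$-pair $(\theta,\omega)$ the sections
$$S_t(x)=B_t(x,R_*),\qquad x\in X,\quad 0<t\leq1,$$
have the following properties.
\begin{enumerate}[(i)]
\item\label{engulf} If $y\in S_{t/K}(x)$, then $S_{t/K}(y)\subset S_t(x)$.
\item\label{doubling} $\int_{S_t(x)}\omega^n\leq C\int_{S_{t/K}(x)}\omega^n$.
\item\label{decay} If $\Delta_\omega v=0$ in $S_t(x)$, then $\osc_{S_{t/K}(x)}v\leq\sigma\osc_{S_t(x)}v$.
\item\label{harn sect} If $\Delta_\omega v=0$ and $v\geq0$ in $S_t(x)$, then $\sup_{S_{t/K}(x)}v\leq C\inf_{S_{t/K}(x)}v$.
\end{enumerate}
\end{theorem}

The only curvature information we use about $\theta_t$ is a lower Ricci bound. This controls the $\theta_t$-Laplacian of a distance function, but a barrier for $\Delta_\omega$ requires a one-sided bound on the whole complex Hessian. The next result provides it, and replaces the supporting planes of the real theory.

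\begin{theorem}\label{thm approx}
Let $\theta$ be a K\"ahler form on $X$ with $\Ric(\theta)\geq-\theta$. For every function $\chi$ which is $1$-Lipschitz with respect to $\theta$ and every $0<r\leq1$, there is $\rho\in C^\infty(X)$ with
$$|\rho-\chi|\leq C(n)\,r,\qquad \ddc\rho\geq-\frac{C(n)}{r}\,\theta.$$
\end{theorem}

\begin{remark}
For polarized noncollapsed manifolds, localized quasi-plurisubharmonic functions can be obtained from the peak sections of Donaldson and Sun \cite{DS14} and of Liu and Sz\'ekelyhidi \cite{LS22}. Theorem \ref{thm approx} needs neither a line bundle nor a lower bound on the volume of balls. This matters here, since the classes $[\theta_t]$ need not be integral and we have no a priori noncollapsing estimate for $\theta_t$.
\end{remark}

We also obtain estimates for the nonlinear equation. For $1<a<2$, the notation $C^a$ means $C^{1,a-1}$.

\begin{corollary}\label{cor}
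There are $\gamma\in(0,1)$, $a>2/n$ and $C$, depending only on $X$, $\beta$ and $\Lambda$, such that the following holds for every $\omega=\beta+\ddc\varphi\in\Kc(\beta,\Lambda)$.
\begin{enumerate}[(i)]
\item\label{strict} For $0<t\leq1$ there is $\varphi_t\in C^\infty(X)$ with
$$|\varphi_t-\varphi|\leq Ct,\qquad C^{-1}t^{1-\gamma}\beta\leq\beta+\ddc\varphi_t\leq Ct^{-(n-1)(1-\gamma)}\beta.$$
\item\label{reg} $\norm{\varphi}_{C^a(X)}\leq C$.
\item\label{lip} If $\omega'=\beta+\ddc\varphi'\in\Kc(\beta,\Lambda)$, $p>n$ and $\alpha$ is as in Theorem \ref{main thm}, then
$$\norm{\varphi-\varphi'}_{C^\alpha(X)}\leq C(X,\beta,\Lambda,p)\norm{\frac{\omega^n-\omega'^n}{\beta^n}}_{L^p(X)}.$$
\end{enumerate}
\end{corollary}

\begin{remark}
With $\gamma=0$, the lower bound in \ref{strict} is satisfied by $(1-t)\varphi$. The gain $\gamma>0$ plays the part of strict convexity. Indeed, for a nonzero test function $\eta\geq0$ on an embedded holomorphic disc it gives
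$$\int\eta\,\omega\geq C^{-1}t^{1-\gamma}\int\eta\,\beta-Ct\int|\ddc\eta|,$$
and the right-hand side is positive for small $t$. So the area of the disc has a positive lower bound on $\Kc(\beta,\Lambda)$. Item \ref{reg} should be compared with the theorem of Hu and Zhou \cite{HZ26}, which gives every exponent below $2/n$ from the upper bound on the density alone.
\end{remark}

\begin{remark}
The equation for $v$ in Theorem \ref{main thm} is local, but the assumption on $\omega$ is global. Some global assumption is necessary, see Example \ref{ex local}. We do not treat potentials which solve a Dirichlet problem in a bounded domain.
\end{remark}

The proof of Theorem \ref{thm approx} uses two opposite properties of the solution operator of a Monge-Amp\`ere equation. It lies below its linearization, and it is convex along plurisubharmonic families of data. The second property comes from Schumacher's computation \cite{Sch12}, see also \cite{Ber13}. We use it to get a lower bound at a prescribed point, in the spirit of Berndtsson and Lempert's proof of the Ohsawa-Takegoshi theorem \cite{BL16}. The resulting barrier is combined with an auxiliary Monge-Amp\`ere equation, as in \cite{ADO20,GPT23}, and with Moser's logarithmic estimate. This gives a weak Harnack inequality at each scale. A variance estimate for the resolvent of $\Delta_\omega$ then links the different scales.

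Section \ref{sect ex} contains three examples. Theorem \ref{thm approx} is proved in Section \ref{sect approx}, the weak Harnack inequality in Section \ref{sect weak}, and Theorem \ref{thm sections} in Section \ref{sect sections}. In Section \ref{sect proof} we compare sections with the balls of $\beta$ and deduce Theorem \ref{main thm} and Corollary \ref{cor}.

\subsection{Some examples}\label{sect ex}

\begin{example}
The class $\Kc(\beta,\Lambda)$ is not uniformly elliptic in general. Let $w_1,\ldots,w_n>0$ with $\sum w_j=n$ and $w_1>1$. Define $h$ on $\C^n\setminus\{0\}$ by $\sum|z_j|^2h^{-w_j}=1$. This is the potential of the K\"ahler cone over a weighted Sasakian sphere. The function $\det(h_{j\bar k})$ is invariant under the dilations $z_j\mapsto\lambda^{w_j}z_j$, so it lies between two positive constants.

Using a regularized maximum with a strictly $\beta$-plurisubharmonic function having a small logarithmic pole, we extend $\ddc h$ from a neighborhood of a point to a current in $[\beta]$ which is a K\"ahler form off that point. Smoothing its density gives a sequence in some $\Kc(\beta,\Lambda)$ whose potentials converge uniformly \cite{Kol03}. Since $h(z_1,0)=|z_1|^{2/w_1}$, they are unbounded in $C^a$ for $a>2/w_1$. Letting $w_1\to n$, we also see that no exponent $a>2/n$ in Corollary \ref{cor} works for all $\Lambda$.
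\end{example}

\begin{example}\label{ex local}
The form $\omega=\eps\,i\,dz_1\wedge d\bar z_1+\eps^{-1}i\,dz_2\wedge d\bar z_2$ on the unit ball of $\C^2$ has density $1$. The function $v=e^{L\real z_2}\cos(\eps L\real z_1)$ satisfies $\Delta_\omega v=0$ and is positive if $\eps L\leq1$. Taking $L\to\infty$ shows that local bounds on the density do not imply \eqref{harnack}.

The same functions show that the lower bound on the density cannot be dropped. On a product of two elliptic curves, take a product metric with bounded density which equals $\eps\omega$ on a fixed small ball.
\end{example}

\begin{example}
Theorem \ref{thm sections} also covers families with unbounded densities. Let $\psi$ be smooth with $\Ric(\beta)+\ddc\psi\geq-\beta$ and $\norm{e^{-\psi}}_{L^r(X)}\leq\Lambda$ for some $r>1$. Let $\omega\in[\beta]$ be a K\"ahler form with $\Lambda^{-1}e^{-\psi}\beta^n\leq\omega^n\leq\Lambda e^{-\psi}\beta^n$. The solution $\theta=\beta+\ddc u$ of $\theta^n=e^{u-\psi}\beta^n$ has $\Ric(\theta)\geq-\theta$. By \cite{Kol98}, $(\theta,\omega)$ is an $A$-pair with $A=A(X,\beta,\Lambda,r)$.
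\end{example}

\section{Plurisubharmonic approximation under a lower Ricci bound}\label{sect approx}

In this section and the next one, $\theta$ is a K\"ahler form with $\Ric(\theta)\geq-\theta$. The distance $d$, the balls $B(x,R)$, the volume $|E|=\int_E\theta^n$ and the mean value $\mean{u}{E}$ refer to $\theta$. We write $\theta[u]=\theta+\ddc u$, and call a continuous function $u$ \emph{$\theta$-psh} if $\theta[u]\geq0$. A $1$-Lipschitz function $\eta$ satisfies $i\partial\eta\wedge\bar\partial\eta\leq\theta$ almost everywhere.

\subsection{Background on Ricci curvature and Monge-Amp\`ere equations}\label{sect background}

We use the following classical consequences of the Ricci bound. Here $B=B(x,R)$.
\begin{enumerate}[(R1)]
\item\label{BG} (Bishop-Gromov) $|B(x,R)|\leq C(n,r,R)\,|B(y,r)|$ for $y\in B(x,R)$ and $r>0$.
\item\label{Sob} (\cite{Bus82,MS95}) For Lipschitz $u$ and $q=2n/(n-1)$,
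$$\mean{|u-\mean{u}{B}|}{B}\leq C(n,R)\mean{|\partial u|_\theta}{B},\qquad
\mean{|u-\mean{u}{B}|^q}{B}^{2/q}\leq C(n,R)\mean{|\partial u|^2_\theta}{B}.$$
\item\label{MV} (\cite{Sal92,CY75}) If $u\geq0$ is Lipschitz and $\Delta_\theta u\geq-L$ weakly in $B(x,1)$, with $L\geq0$, then $u(x)\leq C(n)(\mean{u}{B(x,1)}+L)$. If $\Delta_\theta u=0$ in $B(x,1)$, then $|\partial u|_\theta(x)\leq C(n)\osc_{B(x,1)}u$.
\item\label{res} The positive operator $N=(2-\Delta_\theta)^{-1}$ satisfies, for measurable $E\subset B(x,2)$,
$$N\one_E(x)\geq c(n)\frac{|E|}{|B(x,2)|},\qquad N\one_E(y)\leq C(n)e^{-c(n)d(x,y)}.$$
\end{enumerate}
The first inequality in \ref{res} follows from the lower bound for the heat kernel \cite{LY86,Sal92}. For the second, Laplacian comparison shows that $k=\cosh(c(n)d(y,\cdot))$ satisfies $\Delta_\theta k\leq k$ weakly. Hence $Nk(y)\leq k(y)=1$.

We also need three facts which hold for any K\"ahler form.
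\begin{itemize}
\item For $\lambda>0$ and smooth $F$, the equation $\theta[u]^n=e^{\lambda u+F}\theta^n$ has a unique smooth solution with $\theta[u]>0$ \cite{Aub78,Yau78}. It depends smoothly on parameters by the implicit function theorem.
\item A continuous $\theta$-psh function is a uniform limit of smooth ones \cite{Ric68}.
\item For smooth $F$, the largest $\theta$-psh function $v\leq F$ is of class $C^{1,1}$ and satisfies
\begin{equation}\label{envelope}
\theta[v]^n=\one_{\{v=F\}}\,\theta[F]^n,
\end{equation}
see \cite{Ber19,Tos18}.
\end{itemize}

\subsection{Peak functions}

Theorem \ref{thm approx} follows from the existence of one function with a definite peak at each point.

\begin{proposition}\label{prop peak}
There are $c_1,R_1>0$ depending only on $n$ such that, for every $x\in X$, there is a continuous $\theta$-psh function $h_x$ with
$$0\leq h_x\leq1,\qquad h_x(x)\geq2c_1,\qquad h_x\leq c_1\ \text{ outside }B(x,R_1).$$
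\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm approx}]
Replacing $\theta$ and $\chi$ by $\theta/r^2$ and $\chi/r$, we may assume that $r=1$. Let $L=(R_1+3)/c_1$ and
$$\rho_x=\chi(x)+L\,(h_x-h_x(x)).$$
Then $\ddc\rho_x\geq-L\theta$. On $B(x,R_1+1)$ we have $\rho_x\leq\chi+R_1+1+L$. On $B(x,R_1+1)\setminus B(x,R_1)$ we have $\rho_x\leq\chi-2$. Finally, $\rho_x>\chi-1$ on some neighborhood $U_x\subset B(x,R_1)$ of $x$.

Cover $X$ by finitely many $U_{x_j}$ and set
$$\rho(y)=\max\{\rho_{x_j}(y)\mid d(x_j,y)<R_1+1\}.$$
Then $|\rho-\chi|\leq C(n)$. An index with $d(x_j,y)\geq R_1$ never realizes the maximum. So $\rho$ is locally the maximum of a fixed finite family of the $\rho_{x_j}$. Hence it is continuous and $\ddc\rho\geq-L\theta$. It remains to approximate $\rho/L$ by a smooth $\theta$-psh function.
\end{proof}

The proof of Proposition \ref{prop peak} has two steps. The first produces a $\theta$-psh function which attains its maximum on a large set near $x$. It gives no information on the value at $x$ itself.

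\begin{lemma}\label{lem plateau}
There is $\eps=\eps(n)\in(0,1)$ such that, for every $x\in X$, there is a continuous $\theta$-psh function $v$ supported in $B=B(x,2)$ with
$$0\leq v\leq\eps,\qquad |\{v=\eps\}|\geq c(n)|B|.$$
\end{lemma}

\begin{proof}
Let $F$ be smooth with compact support in $B$, with $0\leq F\leq\eps$ and $F=\eps$ on $B(x,1)$. Let $v$ be the largest $\theta$-psh function below $F$. Then $0\leq v\leq F$. The closed positive current $T=\sum_{j=0}^{n-1}\theta[v]^j\wedge\theta^{n-1-j}$ has bounded coefficients, and $\theta[v]^n-\theta^n=\ddc v\wedge T$. Since $v$ has compact support in $B$, Stokes' formula gives
$$\int_B\theta\wedge T=n|B|,\qquad
\int_Xi\partial v\wedge\bar\partial v\wedge T=\int_Xv\,(\theta^n-\theta[v]^n)\leq\eps|B|.$$
Let $\eta=(1-d(x,\cdot))_+$. Integration by parts and the Cauchy-Schwarz inequality yield
$$\left|\int_X\eta\,(\theta[v]^n-\theta^n)\right|\leq\sqrt{n\eps}\,|B|.$$
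By \eqref{envelope}, $\theta[v]^n=\one_{\{v=\eps\}}\theta^n$ on $B(x,1)$. Therefore
$$|\{v=\eps\}|\geq\int_X\eta\,\theta[v]^n\geq\tfrac12|B(x,1/2)|-\sqrt{n\eps}\,|B|.$$
We conclude by \ref{BG}, taking $\eps$ small.
\end{proof}

For the second step, given a smooth function $\psi$, let $u=\Reg\psi$ be the solution of
\begin{equation}\label{def R}
\theta[u]^n=e^{2u-\psi}\theta^n,\qquad\theta[u]>0.
\end{equation}
We have $\Reg0=0$, and the maximum principle gives
\begin{equation}\label{R mono}
\min_X(\psi-\psi')\leq2(\Reg\psi-\Reg\psi')\leq\max_X(\psi-\psi').
\end{equation}
So $\Reg$ extends continuously to $C^0(X)$, and its values are $\theta$-psh. Moreover
\begin{equation}\label{R prop}
\Reg\psi\leq N\psi,\qquad\int_Xe^{2\Reg\psi-\psi}\theta^n=\int_X\theta^n.
\end{equation}
It is enough to check this for smooth $\psi$. The inequality follows from $\Delta_\theta u\geq\log(\theta[u]^n/\theta^n)=2u-\psi$, and the identity from Stokes' formula.

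\begin{lemma}\label{lem convex}
If $v$ is continuous and $\theta$-psh, then $s\mapsto\Reg\big((v+s)_+\big)(y)$ is convex on $\R$ for every $y\in X$.
\end{lemma}

\begin{proof}
By \eqref{R mono}, we may assume that $v$ is smooth and replace $(v+s)_+$ by $\psi_s=m(v+s)$, where $m$ is smooth and convex with $0\leq m'\leq1$. Let $u_s=\Reg\psi_s$. Dots denote derivatives in $s$. In this proof, $\Delta$ and the norms refer to $\theta[u_s]$, and $V$ is the $(1,0)$-gradient of $\dot u$ for this metric. For a form $\alpha=i\sum\alpha_{j\bar k}dz_j\wedge d\bar z_k$ we write $\alpha(V)=\sum\alpha_{j\bar k}V^j\overline{V^k}$.

Differentiating \eqref{def R} twice, we get
$$\Delta\dot u=2\dot u-\dot\psi,\qquad \Delta\ddot u=|\ddc\dot u|^2+2\ddot u-\ddot\psi.$$
From \eqref{def R} and the Ricci bound,
$$\Ric(\theta[u])=\Ric(\theta)-2\ddc u+\ddc\psi\geq-2\theta[u]+\theta[\psi].$$
Bochner's formula then gives
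\begin{align*}
\Delta|\partial\dot u|^2&\geq|\ddc\dot u|^2+2\real V(\Delta\dot u)+\Ric(\theta[u])(V)\\
&\geq|\ddc\dot u|^2+2|\partial\dot u|^2-2\real(V\dot\psi)+\theta[\psi](V).
\end{align*}
Hence
\begin{align*}
(2-\Delta)\left(\ddot u-|\partial\dot u|^2\right)
&\geq\ddot\psi-2\real(V\dot\psi)+\theta[\psi](V)\\
&=m''\,|1-Vv|^2+(1-m')\,\theta(V)+m'\,\theta[v](V)\geq0.
\end{align*}
By the maximum principle, $\ddot u\geq|\partial\dot u|^2\geq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop peak}]
Let $v$ be given by Lemma \ref{lem plateau} and let $E=\{v=\eps\}$. For $0\leq s\leq\eps$, put
$$\psi_s=(v-\eps+s)_+,\qquad u_s=\Reg\psi_s.$$
Then $0\leq\psi_s\leq s$, and so $0\leq2u_s\leq s$ by \eqref{R mono}. Also $\psi_s/s\to\one_E$ pointwise as $s\to0$.

By Lemma \ref{lem convex}, $u_s/s$ decreases to a function $w$ as $s$ decreases to $0$. The inequality in \eqref{R prop} gives $w\leq N\one_E$. The identity in \eqref{R prop} gives $\int_X(2u_s-\psi_s)\theta^n=O(s^2)$, so that
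$$\int_Xw\,\theta^n=\frac{|E|}{2}=\int_XN\one_E\,\theta^n.$$
Thus $w=N\one_E$ almost everywhere. Since $u_\eps\geq\eps w$, and since $u_\eps$ and $N\one_E$ are continuous, we obtain
$$\eps N\one_E\leq u_\eps\leq Nv\leq\eps N\one_{B(x,2)}\quad\text{everywhere on }X.$$
By \ref{res}, the function $h_x=u_\eps$ has the required properties.
\end{proof}

\section{Weak Harnack inequality at unit scale}\label{sect weak}

Let $(\theta,\omega)$ be an $A$-pair, with potential $\varphi$. Constants in this section depend only on $n$ and $A$, unless another parameter is displayed. We prove the following estimate.

\begin{proposition}\label{prop weak}
There is $R_0\geq1$ with the following property. Let $R\geq R_0$, and let $v>0$ be of class $C^2$ in $B(x,R+2)$ with $h:=v-\Delta_\omega v\geq0$. Then
$$\mean{\log_+\frac{v}{v(x)}+\log_+\frac{h}{v(x)}}{B(x,R)}\leq C(R).$$
\end{proposition}

\subsection{Two barriers}

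\begin{lemma}\label{lem W}
There are $c_0\in(0,1)$ and $C_0\geq1$ such that, for every $x\in X$, there is $W_x\in C^\infty(X)$ with
$$W_x\geq1+c_0\,d(x,\cdot),\qquad W_x(x)\leq C_0,\qquad\Delta_\omega W_x\leq\tfrac12.$$
\end{lemma}

\begin{proof}
Theorem \ref{thm approx}, applied to $-d(x,\cdot)$, gives $L=L(n)\geq1$ and a smooth $\rho$ with $|\rho-d(x,\cdot)|\leq L$ and $\ddc\rho\leq L\theta$. Then $\ddc(\rho+L\varphi)\leq L\omega$. We take
\[W_x=1+\frac{\rho+L+L(\varphi+A)}{2nL}.\qedhere\]
\end{proof}

The second barrier comes from the energy method of \cite{Yau78}, localized so that only relative volumes appear.

\begin{lemma}\label{lem psi}
Let $R,M\geq1$ and $B=B(x,R)$. There is $\delta=\delta(n,R,M)>0$ such that, for every compact $E\subset B$ with $|E|<\delta|B|$, there is $\psi\in C^\infty(X)$ with
$$\theta[\psi]>0,\qquad-2\leq\psi\leq0,\qquad\theta[\psi]^n\geq M\theta^n\ \text{ on }E.$$
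\end{lemma}

\begin{proof}
Choose a smooth function $f$ with $0\leq f\leq e^2M$ and $f=e^2M$ on $E$, whose support lies in $B$ and has volume at most $\delta|B|$. Solve
$$\theta[\psi]^n=e^\psi(1+f)\,\theta^n.$$
By the maximum principle, $\psi\leq0$, and $\psi$ attains its minimum in $B$. It suffices to show that $\psi\geq-2$ in $B$.

Let $\zeta\geq0$ be Lipschitz, nondecreasing and zero on $(-\infty,1]$. Integration by parts gives
\begin{equation}\label{energy}
\frac1n\int_X\zeta'(-\psi)|\partial\psi|^2_\theta\,\theta^n
\leq\int_X\zeta(-\psi)\,(\theta[\psi]^n-\theta^n)
\leq\int_X\zeta(-\psi)\left(f-\tfrac12\right)\theta^n.
\end{equation}
Letting $\zeta$ increase to $\one_{(1,\infty)}$, we get $|\{\psi<-1\}|\leq2\int_Xf\theta^n\leq|B|/2$ if $\delta$ is small.

For $k\geq1$, put $w_k=(-\psi-k)_+$ and $a(k)=|\{w_k>0\}\cap B|/|B|$. The function $w_k$ vanishes on half of $B$. So \ref{Sob}, \eqref{energy} and H\"older's inequality give
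$$\mean{w_k^q}{B}^{2/q}\leq C(R)\mean{w_kf}{B}\leq C(R)\mean{w_k^q}{B}^{1/q}\mean{f^{2n}}{B}^{1/2n}a(k)^{1/2},$$
because $\frac1q+\frac1{2n}+\frac12=1$. Hence, for $l>k\geq1$,
$$(l-k)\,a(l)^{1/q}\leq C(R)\,M\delta^{1/2n}\,a(k)^{1/2}.$$
Since $q>2$, De Giorgi's iteration shows that $a(k)=0$ for $k=1+C(R)M\delta^{1/2n}$. This number is at most $2$ if $\delta$ is small.
\end{proof}

\subsection{Estimates for supersolutions}

The two barriers together give a measure estimate of Alexandrov-Bakelman-Pucci type.

\begin{lemma}\label{lem ABP}
There are $C_1\geq1$ and $\delta_0>0$ such that the following holds with $R_0=1+C_1/c_0$. If $v>0$ is of class $C^2$ and $\Delta_\omega v\leq v$ in $B=B(x,R_0)$, then
$$|\{v\leq C_1v(x)\}\cap B|\geq\delta_0|B|.$$
\end{lemma}

\begin{proof}
We may assume that $v(x)=1$. Let $C_1=C_0+2A+3$. Choose $M$ with $n(Me^{-A})^{1/n}>C_1+1+n$, and let $\delta_0=\delta(n,R_0,M)$. The set
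$$E=\{y\in B\mid v(y)+c_0\,d(x,y)\leq C_1\}$$
is compact. Suppose that $|E|<\delta_0|B|$, and let $\psi$ be given by Lemma \ref{lem psi}. The function $H=v+W_x+\varphi-\psi$ satisfies
$$H(x)\leq C_1-A,\qquad H\geq v+c_0\,d(x,\cdot)-A.$$
So $H$ attains its minimum over $B$ at a point of $E$. At this point, by the arithmetic-geometric mean inequality,
$$0\leq\Delta_\omega H\leq C_1+1+n-\tr_\omega\theta[\psi]\leq C_1+1+n-n(Me^{-A})^{1/n}<0,$$
which is a contradiction.
\end{proof}

We also need the Chern-Levine-Nirenberg inequality with Lipschitz cut-off functions.

\begin{lemma}\label{lem CLN}
For $R\geq1$ we have $\mean{\tr_\theta\omega+\tr_\omega\theta}{B(x,R)}\leq C(R)$.
\end{lemma}

\begin{proof}
Let $\eta=\min\{1,(R+1-d(x,\cdot))_+\}$ and $T=\omega^j\wedge\theta^{n-1-j}$, where $0\leq j\leq n-1$. Integration by parts gives
$$\int_X\eta^2\,\ddc e^\varphi\wedge T\leq\int_Xe^\varphi\left(\eta^2\,i\partial\varphi\wedge\bar\partial\varphi+i\partial\eta\wedge\bar\partial\eta\right)\wedge T.$$
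Since $\ddc e^\varphi=e^\varphi(\omega-\theta+i\partial\varphi\wedge\bar\partial\varphi)$, it follows that
$$\int_{B(x,R)}\omega\wedge T\leq2e^{2A}\int_{B(x,R+1)}\theta\wedge T.$$
By induction and \ref{BG}, $\int_{B(x,R)}\omega^j\wedge\theta^{n-j}\leq C(R)|B(x,R)|$ for all $j$. The cases $j=1$ and $j=n-1$ give the claim, as $\omega^n$ and $\theta^n$ are comparable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop weak}]
Let $R_0$ be as in Lemma \ref{lem ABP}. Put $B=B(x,R)$ and $\ell=\log v$, and let $\eta$ be as in the previous proof. Following \cite{Mos61}, we multiply the identity
$$\frac hv+|\partial\ell|^2_\omega=1-\Delta_\omega\ell$$
by $\eta^2$ and integrate against $\omega^n$. Since $|\partial\eta|^2_\omega\leq\tr_\omega\theta$, Lemma \ref{lem CLN} gives
\begin{equation}\label{log est}
\int_X\eta^2\left(\frac hv+\frac12|\partial\ell|^2_\omega\right)\omega^n\leq\int_X\left(\eta^2+2|\partial\eta|^2_\omega\right)\omega^n\leq C(R)|B|.
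\end{equation}
Next, $|\partial\ell|^2_\theta\leq|\partial\ell|^2_\omega\tr_\theta\omega$. The Cauchy-Schwarz inequality and Lemma \ref{lem CLN} therefore bound $\mean{|\partial\ell|_\theta}{B}$, and \ref{Sob} yields
$$\mean{|\ell-\mean{\ell}{B}|}{B}\leq C(R).$$
By Lemma \ref{lem ABP} and \ref{BG}, we have $\ell\leq\ell(x)+\log C_1$ on a subset of $B$ of volume at least $c(R)|B|$. Hence $\mean{\ell}{B}\leq\ell(x)+C(R)$, which bounds the mean of $\log_+(v/v(x))$. For the other term we use \eqref{log est} and
\[\log_+\frac{h}{v(x)}\leq\frac hv+\log_+\frac{v}{v(x)}.\qedhere\]
\end{proof}

\begin{corollary}\label{cor weak}
Let $R\geq R_0$.
\begin{enumerate}[(i)]
\item\label{growth} Let $v\geq0$ satisfy $\Delta_\omega v=0$ in $B(x,5R)$. If $v\geq m$ on a subset of $B(x,R)$ of volume at least $\tau|B(x,R)|$, where $\tau>0$, then $v\geq c(R,\tau)\,m$ on $B(x,R)$.
\item\label{resolvent} Let $h\geq0$ be smooth on $X$, and let $\kappa>0$ satisfy $(1-\Delta_\omega)^{-1}h\,(x)\leq\kappa$. Then $\mean{\log_+(h/\kappa)}{B(x,R)}\leq C(R)$. In particular, $h(y)\leq C\kappa$ for some $y\in B(x,R_0)$.
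\end{enumerate}
\end{corollary}

\begin{proof}
For \ref{growth}, let $y\in B(x,R)$. Then $B(x,R)\subset B(y,2R)$ and $B(y,2R+2)\subset B(x,5R)$. Apply Proposition \ref{prop weak} to $v+\eps$ on $B(y,2R)$, use \ref{BG}, and let $\eps\to0$. For \ref{resolvent}, apply it to $v=(1-\Delta_\omega)^{-1}(h+\kappa)$.
\end{proof}

\section{Sections and the Harnack inequality}\label{sect sections}

We fix an $A$-pair $(\theta,\omega)$ and use the forms $\theta_t$ of \eqref{def phit}. Constants still depend only on $n$ and $A$. Equations of the type \eqref{def phit} appear as time steps of the K\"ahler-Ricci flow \cite{Rub08} and in Berman's approximation of envelopes \cite{Ber19}. For us their point is that they reproduce the assumptions at every scale.

\begin{lemma}\label{lem scale}
For $0<t\leq1$ we have $|\varphi_t-\varphi|\leq2At$, and $(\theta_t,\omega/t)$ is a $4A$-pair.
\end{lemma}

\begin{proof}
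At a maximum point of $\varphi_t-\varphi$ we have $t\theta_t\leq\omega$, so that $(\varphi_t-\varphi)/t+\varphi\leq A$ there. Arguing likewise at a minimum point, we get $|\varphi_t-\varphi|\leq2At$. Equation \eqref{def phit} then gives $|\log(\omega^n/(t\theta_t)^n)|\leq4A$. Finally,
\[\Ric(\theta_t)=\Ric(\theta)-\left(\theta_t-\frac\omega t\right)-(\omega-\theta)\geq-\theta_t+\left(\frac1t-1\right)\omega\geq-\theta_t.\qedhere\]
\end{proof}

The results of Section \ref{sect weak} thus apply \emph{at scale $t$}, that is, to the pair $(\theta_t,\omega/t)$. From now on $c_0,C_0,C_1,R_0$ denote the constants for $4A$-pairs. Relative volumes computed with $\theta_t^n$ and with $\omega^n$ agree up to a constant factor. The operator at scale $t$ is $t\Delta_\omega$, and its resolvent
$$G_t=(1-t\Delta_\omega)^{-1}$$
is a positive operator with $G_t1=1$. It satisfies
\begin{equation}\label{res id}
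t\,\partial_tG_t=G_t^2-G_t.
\end{equation}
We write $W_{t,x}$ for the barrier of Lemma \ref{lem W} at scale $t$, so that
\begin{equation}\label{Wt}
W_{t,x}\geq1+c_0\,d_t(x,\cdot),\qquad W_{t,x}(x)\leq C_0,\qquad t\Delta_\omega W_{t,x}\leq\tfrac12.
\end{equation}

\subsection{Comparison between scales}

If $s\leq2t$, then $s\Delta_\omega W_{t,x}\leq W_{t,x}$. So the barrier at scale $t$ is a supersolution at every such scale $s$.

\begin{lemma}\label{lem coarse}
If $s,t\in(0,1]$ and $s\leq2t$, then $d_t\leq C_2(1+d_s)$ for a constant $C_2$.
\end{lemma}

\begin{proof}
Let $d_s(x,y)\leq1$. We apply Proposition \ref{prop weak} at scale $s$ to $W_{t,x}$ and to $W_{t,y}$, on balls of radius $R_0+1$ centered at $x$ and $y$. With \ref{BG}, this bounds the mean of $\log W_{t,x}+\log W_{t,y}$ over $B_s(x,1)$. So both functions are at most $C$ at some common point, and \eqref{Wt} gives $d_t(x,y)\leq C$. The general case follows by subdividing a minimizing geodesic of $\theta_s$.
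\end{proof}

The main step is to turn this bound into a contraction. We set
$$R_*=4C_0C_1/c_0\geq R_0.$$

\begin{proposition}\label{prop contraction}
There is $K>1$ such that, for $0<t\leq1$,
\begin{equation}\label{contraction}
d_t\leq\frac{R_*}{2}+\frac{1}{40}\,d_{t/K}.
\end{equation}
\end{proposition}

\begin{proof}
By subdividing geodesics, it suffices to show that $d_{t/K}(x,z)\leq20R_*$ implies $d_t(x,z)\leq R_*/2$. Fix such points $x,z$. By Lemma \ref{lem coarse},
$$d_s(x,z)\leq R:=C_2(1+20R_*)\qquad\text{for all }s\in[t/K,t].$$
The number $R$ does not depend on $K$, and neither do the constants below.

\emph{Choice of a scale.} Let $V=e^{-W_{t,x}}$. Then $0<V<1$ and $t\Delta_\omega V\geq-1$. Hence $G_sV=V+sG_s\Delta_\omega V\geq V-s/t$. It follows that the variance
$$Q_s=G_s(V^2)-(G_sV)^2\geq0$$
satisfies $Q_s\leq G_s(V^2)-V^2+2s/t$. By \eqref{res id},
$$G_sQ_s\leq s\,\partial_sG_s(V^2)+\frac{2s}{t}.$$
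Since $0\leq G_s(V^2)\leq1$, integration gives
$$\int_{t/K}^tG_sQ_s(x)\,\frac{ds}{s}\leq3.$$
We can therefore fix $s\in[t/K,t]$ with $G_sQ_s(x)\leq\kappa:=3/\log K$.

\emph{At this scale $V$ is almost constant in measure.} By Corollary \ref{cor weak}\ref{resolvent}, there is $y\in B_s(x,R_0)$ with $Q_s(y)\leq C\kappa$. With $m=G_sV(y)$, this reads
$$G_s\big((V-m)^2\big)(y)\leq C\kappa.$$
Let $B=B_s(y,R+2R_0)$. A second application of the same corollary gives
$$\mean{\log_+\frac{(V-m)^2}{\kappa}}{B}\leq C.$$
Let $\eta=e^{-C_0C_1}/4$ and $Z=\{|V-m|>\eta\}\cap B$. For large $K$, the relative volume of $Z$ in $B$ is at most $C/\log(\eta^2/\kappa)$. This tends to $0$ as $K\to\infty$.

\emph{Conclusion.} By Lemma \ref{lem ABP} at scale $s$ and \ref{BG}, each of the sets
$$\{W_{t,x}\leq C_0C_1\}\cap B_s(x,R_0),\qquad\{W_{t,z}\leq C_0C_1\}\cap B_s(z,R_0)$$
is contained in $B$ and has relative volume at least $c$. We fix $K$ so large that neither is contained in $Z$. Choose $x'$ in the first set and $z'$ in the second, both outside $Z$. Then
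$$V(z')\geq V(x')-2\eta\geq\tfrac12e^{-C_0C_1},$$
so $W_{t,x}(z')\leq C_0C_1+1$. By \eqref{Wt},
\[d_t(x,z)\leq d_t(x,z')+d_t(z,z')\leq\frac{2C_0C_1}{c_0}=\frac{R_*}{2}.\qedhere\]
\end{proof}

\subsection{Harnack inequality on sections}

\begin{proof}[Proof of Theorem \ref{thm sections}]
Let $R_*$ and $K$ be as above. By \eqref{contraction},
\begin{equation}\label{nested}
B_{t/K}(x,20R_*)\subset S_t(x),
\end{equation}
which implies \ref{engulf}. A bounded number of applications of Lemma \ref{lem coarse} gives $d_{t/K}\leq C(1+d_t)$. Thus $S_t(x)\subset B_{t/K}(x,C)$, and \ref{doubling} follows from \ref{BG} at scale $t/K$.

For \ref{decay}, we may assume that the infimum and the supremum of $v$ on $S_t(x)$ are $0$ and $1$. One of the functions $v$ and $1-v$ is at least $1/2$ on half of $S_{t/K}(x)$. By \eqref{nested} and Corollary \ref{cor weak}\ref{growth}, this function is at least $c$ on all of $S_{t/K}(x)$. This gives \ref{decay} with $\sigma=1-c$.

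We derive \ref{harn sect} by a chain argument of the kind used in \cite{KS80}. Put $t_j=t/K^j$ and $m=\inf_{S_{t_1}(x)}v$. We claim that there is a constant $L\geq2$ such that
\begin{equation}\label{inf growth}
\inf_{S_{t_j}(y)}v\leq L^jm\qquad\text{for all }y\in B_{t_1}(x,3R_*)\text{ and }j\geq1.
\end{equation}
For $j=1$, apply Corollary \ref{cor weak}\ref{growth} at scale $t_1$ to the subset $S_{t_1}(y)$ of $B_{t_1}(x,4R_*)$. To pass from $j$ to $j+1$, apply it at scale $t_j$ to the subset $S_{t_{j+1}}(y)$ of $S_{t_j}(y)$, whose relative volume is bounded below by \ref{doubling}. In each case the five times larger ball lies in $S_t(x)$, by \eqref{nested}.

Choose an integer $l$ with $L\sigma^l\leq1/2$. Suppose that $v(y_1)>2L^{l+1}m$ for some $y_1\in S_{t_1}(x)$. We construct points $y_j\in B_{t_1}(x,3R_*)$ with
$$y_{j+1}\in S_{t_j}(y_j),\qquad v(y_{j+1})>L\,v(y_j).$$
Given $y_1,\ldots,y_j$, we have $v(y_j)>2L^{j+l}m$. By \eqref{inf growth}, the oscillation of $v$ on $S_{t_{j+l}}(y_j)$ exceeds $v(y_j)/2$. Since $v\geq0$, property \ref{decay} gives
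$$\sup_{S_{t_j}(y_j)}v>\tfrac12\sigma^{-l}v(y_j)\geq L\,v(y_j),$$
and we can choose $y_{j+1}$. By \eqref{contraction}, for $i\leq j$,
$$d_{t_i}(y_i,y_{j+1})\leq R_*+\frac{R_*}{2}+\frac1{40}\,d_{t_{i+1}}(y_{i+1},y_{j+1}).$$
Downward induction on $i$ gives $d_{t_i}(y_i,y_{j+1})\leq2R_*$. In particular $y_{j+1}\in B_{t_1}(x,3R_*)$, so the construction continues.

Now $v(y_j)\to\infty$, while $B_{t_1}(x,3R_*)$ is relatively compact in $S_t(x)$. This contradiction shows that $v\leq2L^{l+1}m$ on $S_{t/K}(x)$.
\end{proof}

\section{Proof of the main result}\label{sect proof}

Let $\omega=\beta+\ddc\varphi\in\Kc(\beta,\Lambda)$. By Remark \ref{rem Yau}, we may apply Section \ref{sect sections} with $\theta=\beta$. Constants now depend on $X$, $\beta$ and $\Lambda$. We first show that the sections shrink to points at a uniform rate.

\begin{lemma}\label{lem size}
There is $\gamma\in(0,1)$ such that, for $0<t\leq1$,
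\begin{equation}\label{two sided}
c\,t^{1-\gamma}\beta\leq t\theta_t\leq C\,t^{-(n-1)(1-\gamma)}\beta.
\end{equation}
In particular, denoting by $B_\beta$ the balls of $\beta$,
\begin{equation}\label{size}
B_\beta(x,c\,t^{n/2})\subset S_t(x)\subset B_\beta(x,Ct^{\gamma/2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $T_s=\tr_{\theta_s}\beta$. Since $\Ric(\theta_s)\geq-\theta_s$, the Chern-Lu inequality \cite{Lu68} gives $\Delta_{\theta_s}\log T_s\geq-1-bT_s$, with $b=b(X,\beta)\geq0$. Also $\Delta_{\theta_s}\varphi_s=ns-T_s$ and $|\varphi_s|\leq3A$. The maximum principle applied to $\log T_s-(b+1)\varphi_s$ yields
\begin{equation}\label{chern lu}
T_s\leq C,\qquad\text{and hence}\qquad\Delta_{\theta_s}\log T_s\geq-C.
\end{equation}

Next we show that small sections have small diameter. Fix $x\in X$ and $t\leq1/2$. The positive function $g=\tr_\omega\beta=n-\Delta_\omega\varphi$ satisfies $G_1g=n+\varphi-G_1\varphi\leq n+2A$. By \eqref{res id} we have $\partial_s(sG_s)=G_s^2$, so
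$$\int_t^1G_s^2g(x)\,ds\leq n+2A.$$
Hence there is $s\in[t,1]$ with $G_s^2(sg)(x)\leq\kappa:=(n+2A)/|\log t|$.

By Lemma \ref{lem coarse}, $S_t(x)\subset B_s(x,R)$ with $R=C_2(1+R_*)$. Corollary \ref{cor weak}\ref{resolvent} gives a point $y\in B_s(x,R_0)$ with $G_s(sg)(y)\leq C\kappa$. Applied once more at $y$, it gives
$$\mean{\log_+(sg/\kappa)}{B_s(x,R+1)}\leq C.$$
Now $T_s\leq sg\cdot\tr_{\theta_s}(\omega/s)$. By Lemma \ref{lem CLN}, the same bound therefore holds for $\log_+(T_s/\kappa)$. From \eqref{chern lu} and \ref{MV} we conclude that $T_s\leq C\kappa$ on $B_s(x,R)$. Since $\beta\leq T_s\theta_s$, this shows that
$$\diam_\beta S_t(x)\leq C|\log t|^{-1/2}.$$

Fix a finite cover of $X$ by coordinate balls, each relatively compact in its chart. There is now a constant $t_0>0$ such that, for $t\leq t_0$, every section $S_t(x)$ lies in one of these balls. The real and imaginary parts of the coordinates $z_k$ are harmonic for every K\"ahler form. Iterating Theorem \ref{thm sections}\ref{decay}, we find $\gamma\in(0,1)$ such that their oscillation on $S_t(x)$ is at most $Ct^{\gamma/2}$. The gradient estimate in \ref{MV}, applied to $\theta_t$, gives
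$$T_t(x)\leq C\sum_k|\partial z_k|^2_{\theta_t}(x)\leq Ct^\gamma.$$
For $t\geq t_0$ this bound follows from \eqref{chern lu}. This proves the lower bound in \eqref{two sided}. The upper bound follows because $(t\theta_t)^n\leq C\beta^n$. In particular $c\,t^{-\gamma}\beta\leq\theta_t\leq Ct^{-n}\beta$, which gives \eqref{size}.
\end{proof}

To handle the right-hand side we use the linear case of the main theorem of \cite{ADO20}.

\begin{theorem}\label{ADO}
Let $D\subset\C^n$ be a bounded domain and let $q>n$. Let $(a^{j\bar k})$ be a measurable, positive definite Hermitian matrix function on $D$ with determinant at least $1$. If $w\in W^{2,q}_{\mathrm{loc}}(D)\cap C^0(\overline D)$ vanishes on $\partial D$, then
$$\sup_D|w|\leq C(n,q,\diam D)\,\Big\|\sum_{j,k}a^{j\bar k}w_{j\bar k}\Big\|_{L^q(D)}.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main thm}]
We may enlarge $E$ to a connected compact subset of $\Omega$. By \eqref{size}, there is $\tau\in(0,t_0]$, depending also on $E$ and $\Omega$, such that $S_t(x)$ is relatively compact in $\Omega$ for $x\in E$ and $t\leq\tau$.

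Fix such $x$ and $t$, and a ball $D$ of our finite cover containing $S_t(x)$. Let $w\in W^{2,p}(D)\subset C^0(\overline D)$ be the solution of
$$\Delta_\omega w=f\one_{S_t(x)}\ \text{ in }D,\qquad w=0\ \text{ on }\partial D.$$
The determinant of the coefficient matrix of $\Delta_\omega$ is at least $c$. Theorem \ref{ADO} with $q=(n+p)/2$, H\"older's inequality and \eqref{size} give
\begin{equation}\label{w small}
\sup_D|w|\leq Ct^\nu\norm{f}_{L^p(\Omega)},\qquad\nu=n\gamma\left(\frac1q-\frac1p\right)>0.
\end{equation}
Since $\Delta_\omega(v-w)=0$ in $S_t(x)$, Theorem \ref{thm sections}\ref{decay} yields
$$\osc_{S_{t/K}(x)}v\leq\sigma\osc_{S_t(x)}v+Ct^\nu\norm{f}_{L^p(\Omega)}.$$
Choose $\nu'\in(0,\nu)$ with $K^{-\nu'}>\sigma$. By iteration, for $t=\tau/K^j$,
$$\osc_{S_t(x)}v\leq Ct^{\nu'}\left(\norm{v}_{L^\infty(\Omega)}+\norm{f}_{L^p(\Omega)}\right).$$
With the first inclusion in \eqref{size}, this proves \eqref{holder} for $\alpha=2\nu'/n$.

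Now assume that $v\geq0$, and take $t=\tau$. The function $v-w+\sup_D|w|$ is a nonnegative solution of the homogeneous equation in $S_\tau(x)$. Theorem \ref{thm sections}\ref{harn sect} and \eqref{w small} give
$$\sup_{S_{\tau/K}(x)}v\leq C\Big(\inf_{S_{\tau/K}(x)}v+\norm{f}_{L^p(\Omega)}\Big).$$
By \eqref{size}, the section $S_{\tau/K}(x)$ contains a $\beta$-ball centered at $x$ whose radius does not depend on $\omega$. Covering the connected set $E$ by finitely many such balls, we obtain \eqref{harnack}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Item \ref{strict} follows from Lemma \ref{lem scale} and \eqref{two sided}.

Item \ref{reg} follows by interpolation, in the spirit of \cite{HZ26}. Let $m=1+(n-1)(1-\gamma)<n$, and choose $a\neq1$ with $2/n<a<2/m$. The function $w=\varphi_{t/2}-\varphi_t$ satisfies $|w|\leq Ct$ and $|\Delta_\beta w|\leq Ct^{1-m}$. The interior estimates for $\Delta_\beta$ on balls of radius $t^{m/2}$ give
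$$\norm{w}_{C^a(X)}\leq Ct^{1-am/2}.$$
We sum over $t=2^{-j}$, $j\geq0$, recalling that $\varphi_1=0$.

For \ref{lip}, Yau's theorem \cite{Yau78} and the implicit function theorem give a smooth path of K\"ahler forms $\omega_s=\beta+\ddc u_s$ from $\omega$ to $\omega'$ with
$$\omega_s^n=(1-s)\,\omega^n+s\,\omega'^n.$$
This path stays in $\Kc(\beta,\Lambda)$, and $\Delta_{\omega_s}\dot u_s=(\omega'^n-\omega^n)/\omega_s^n$. Applying \eqref{global} to $\dot u_s$ and integrating in $s$, we bound the H\"older seminorm of $\varphi-\varphi'$. This function vanishes somewhere, because $\sup_X\varphi=\sup_X\varphi'$. The bound for the full norm follows.
\end{proof}

\end{document}
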